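\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}
\def\OO{\mathcal O}
\def\II{\mathcal I}
\def\JJ{\mathcal J}
\def\FF{\mathcal F}
\def\HH{\mathcal H}
\def\QQ{\mathbb Q}
\def\ZZ{\mathbb Z}
\def\fa{\mathfrak a}
\DeclareMathOperator{\ld}{ld}
\DeclareMathOperator{\lct}{lct}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\Pic}{Pic}

\title[Divisors of exponential degree on abelian varieties]{Flags of abelian subvarieties and singularities of divisors of exponential degree}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Abelian variety, polarization, log canonical threshold}
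\subjclass[2020]{Primary 14K25; Secondary 14B05, 14F18}

\begin{document}

\begin{abstract}
Let $(A,L)$ be a general polarized abelian variety of dimension $g$ and type $(1,\dots,1,d)$. We find the exponential rate at which $d$ may grow while all divisors stay mildly singular:

--- every effective $\QQ$-divisor $D\equiv L$ gives a purely log terminal pair if $d\le \exp(g-C\log^3g)$, whereas some $(A,D)$ is not log canonical if $d\ge e^g$;

--- for the divisors $D\in\frac1m|mL|$ with $m$ fixed, the sharp rate is $(1+1/m)^{m+1}$ in place of $e$.
\end{abstract}

\maketitle

\section*{Introduction}

Koll\'ar \cite{K} proved that a principally polarized abelian variety and its theta divisor form a log canonical pair. Ein and Lazarsfeld \cite{EL} extended this to $\QQ$-divisors and showed that irreducible theta divisors are normal with rational singularities; see also \cite{H1}. Hacon \cite[Theorem 4.1]{H2} treated polarizations $L$ of type $(1,\dots,1,2)$. Unless $(A,L)$ splits off an elliptic curve, $(A,\frac1mG)$ is log canonical for all $G\in|mL|$. He asked about the types $(1,\dots,1,3)$ and $(1,\dots,1,4)$.

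Write $g=\dim A$ and $d=h^0(L)$. On simple abelian varieties, Debarre and Hacon \cite{DH} proved that the pairs $(A,\frac1mG)$ are purely log terminal for $d<2\sqrt g-1$. Pareschi \cite{P} reached the range $d<g$ which they had conjectured. Jiang and Liu \cite{JL} showed that his conclusion holds on a Zariski open subset of the moduli space, as does log canonicity for $d\le g$. These linear bounds are the best that we know of in the literature. In the opposite direction, a count of parameters gives a pair which is not log canonical as soon as $L^g>g^g$, that is, for
$$d>g^g/g!\sim e^g/\sqrt{2\pi g}.$$

We show that for a general $(A,L)$ of type $(1,\dots,1,d)$ this count is nearly the only obstruction. If $d\le\exp(g-C\log^3g)$, with $C$ an absolute constant, then $(A,D)$ is purely log terminal for every effective $\QQ$-divisor $D\equiv L$. The same holds for every type whose first hundred entries equal $1$ (Theorem \ref{main}). For a fixed multiple $|mL|$ the range is longer, and we find its sharp rate $(1+1/m)^{m+1}$ (Theorem \ref{fixed}). For example, if $g$ is large and $d\le(4-\epsilon)^g$, then all members of $|L|$ are normal with rational singularities, while for $d\ge4^g$ some member is not log canonical. We also compute the global log canonical threshold of a very general $(A,L)$ of type $(1,\dots,1,d)$, for every $d$, up to a factor tending to $1$ as $g\to\infty$ (Corollary \ref{alpha}). We do not decide whether $g^g/g!$ is the exact threshold.

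The proof specializes $A$ to a variety with a flag of abelian subvarieties. Ito \cite{I1,I2} used such specializations, with elliptic quotients, to bound basepoint-freeness thresholds. Our quotients have large dimension and carry rational polarizations with large denominators. Their positive-dimensional subvarieties have too large a degree to support the relevant multiplier ideals, and the local inequality of \cite{dFEM} then produces the constant $e$. Divisibility of Hodge classes was used to control log canonical centres by Jiang \cite{J}.

\setcounter{section}{-1}
\section{Notation and conventions}

We work over $\mathbb C$. Divisors are integral unless called $\QQ$-divisors, and $\equiv$ is numerical equivalence.

Let $X$ be smooth. For a prime divisor $E$ over $X$ put $v=\operatorname{ord}_E$, and let $\ld(v)$ be its log discrepancy. We call $v$ exceptional if its centre has codimension at least $2$. Let $D$ be an effective $\QQ$-divisor, $\fa$ a nonzero ideal and $t\ge0$ rational. The pair $(X,D+t\cdot\fa)$ is \emph{lc} if $v(D)+tv(\fa)\le\ld(v)$ for all $v$. An lc pair $(X,D)$ is \emph{plt} if $v(D)<\ld(v)$ for all exceptional $v$. A plt pair with $\lfloor D\rfloor=0$ is Kawamata log terminal. If $D$ is prime and $(X,D)$ is plt, then $D$ is normal with rational singularities \cite[9.3.48]{L}.

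By the definitions of the multiplier ideal of $D$ and of the adjoint ideal of a reduced divisor $F$,
\begin{equation}\label{val}
v(\JJ(D))>v(D)-\ld(v),\qquad v(\adj(F))>v(F)-\ld(v),
\end{equation}
the second inequality holding for exceptional $v$.

A \emph{$\QQ$-polarization} on an abelian variety $A$ is an ample rational class $\theta$. It has \emph{type} $(e_1,\dots,e_g)$, with $e_i\in\QQ_{>0}$, if its alternating form on $H_1(A,\ZZ)$ is an orthogonal sum of planes $\ZZ x_i\oplus\ZZ y_i$ with $\theta(x_i,y_i)=e_i$. We impose no divisibility on the $e_i$. For an integral type written $(d_1,\dots,d_g)$ we do assume $d_i\mid d_{i+1}$. Put
\begin{gather*}
\chi(\theta)=\theta^g/g!=e_1\cdots e_g,\qquad \deg Z=\theta^{\dim Z}\cdot[Z],\\
\alpha(A,\theta)=\inf\{\lct(D): D\equiv\theta\text{ an effective $\QQ$-divisor}\},
\end{gather*}
where $[Z]$ is the top-dimensional cycle of the subscheme $Z$. A sheaf $\FF$ is $IT_0$ if $H^i(\FF\otimes P)=0$ for all $i>0$ and all $P\in\Pic^0(A)$.

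\section{Preliminaries}

We use two standard properties of pairs \cite[\S9.5]{L}. First, log canonicity is an open condition in smooth projective families. Second, inversion of adjunction holds: if $T\not\subset\operatorname{Supp}D$ is a smooth divisor and $(T,D|_T)$ is lc, then $(X,D+T)$ is lc near $T$.

\begin{theorem}[{\cite[Theorem 1.1]{dFEM}}]\label{dfem}
Let $\fa$ be a proper ideal of finite colength in the local ring of a point of a smooth $h$-fold. Then its colength is at least $h^h/(h!\,\lct(\fa)^h)$.
\end{theorem}

The same degeneration to monomial ideals gives a discrete variant. Put
$$\ell(m,h)=\left\lceil\frac1h\binom{(m+1)h-1}{h}\right\rceil .$$

\begin{lemma}\label{count}
If moreover $\lct(\fa)\le1/m$ for a positive integer $m$, then the colength of $\fa$ is at least $\ell(m,h)$.
\end{lemma}

\begin{proof}
Passing to an initial ideal preserves the colength and does not increase the threshold, so assume that $\fa$ is monomial. By Howald's theorem \cite[9.3.27]{L}, $(m,\dots,m)$ is not interior to its Newton polyhedron. Hence there are $w_i\ge0$ with $\sum w_i=1$ such that $\sum w_iu_i\ge m$ whenever $z^u\in\fa$. If $z^u$ has degree less than $mh$, the mean of $\sum w_iu_i$ over the cyclic shifts of $u$ is less than $m$. So one of these shifts is not in $\fa$. There are $\binom{(m+1)h-1}{h}$ such monomials, and each orbit has at most $h$ elements.
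\end{proof}

We call $(A,\theta)$ \emph{Hodge general} if all its Hodge classes are polynomials in $\theta$.

\begin{theorem}\label{hodge}
{\rm (i) (Mattuck, \cite[17.4.1]{BL})} A very general polarized abelian variety of any type is Hodge general.

{\rm (ii) (Debarre, \cite{D})} On a general principally polarized abelian sixfold, $\Theta^c/c!$ is not the class of an effective cycle for $2\le c\le5$.
\end{theorem}

For (ii), Debarre shows that the Jacobian locus is a component of the locus where this class is effective.

Let $(A,\theta)$ be Hodge general of type $(e_1,\dots,e_g)$, and let $Z\ne\emptyset$ have codimension $c$. Then $[Z]=\lambda\theta^c/c!$ with $\lambda>0$. Evaluating on the real torus spanned by the first $c$ planes gives $\lambda e_1\cdots e_c\in\ZZ$. Thus
\begin{equation}\label{min}
\deg Z\ \text{ is a positive integer multiple of }\ \frac{\theta^g}{c!\,e_1\cdots e_c}.
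\end{equation}

\section{Ideal sheaves and minimal classes}

Let $s>0$ be rational. We call an ideal $\II$ on $(A,\theta)$ \emph{$s$-positive} if $N\otimes p^*\II$ has no higher cohomology whenever $p:A'\to A$ is an isogeny and $N\equiv tp^*\theta$ is a line bundle with $t>s$.

Multiplier and adjoint ideals commute with \'etale pull-back. So $\JJ(D)$ is $s$-positive for $D\equiv s\theta$, by Nadel vanishing. The same is true of $\adj(F)$ for reduced $F\equiv s\theta$. To see this, take a resolution $\nu:F'\to F$ and apply Kawamata--Viehweg vanishing to
$$0\to N(-F)\to N\otimes\adj(F)\to\nu_*\omega_{F'}\otimes N(-F)\to0 .$$

The next lemma is related to the theorem of \cite{PP2} that nondegenerate subschemes satisfying generic vanishing have minimal class.

\begin{lemma}\label{deg}
If $\II_Z$ is $s$-positive and $Z$ has codimension $c\ge1$, then $\deg Z\le s^c\theta^g/c!$.
\end{lemma}

\begin{proof}
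Put $k=g-c$ and $q(t)=\int_A\operatorname{ch}(\II_Z)e^{t\theta}$. Then
$$q^{(k)}(t)=t^c\theta^g/c!-\deg Z.$$
Fix rational numbers $t>s$ and $\epsilon>0$. Let $p$ be multiplication by a sufficiently divisible $n$. There are line bundles $N\equiv tp^*\theta$ and $H\equiv\epsilon p^*\theta$ with $H$ very ample. Let $\FF_0=p^*\II_Z$, and let $\FF_i$ be the restriction of $\FF_{i-1}$ to a general member of $|H|$. The exact sequences
$$0\to\FF_{i-1}\otimes H^{-1}\to\FF_{i-1}\to\FF_i\to0$$
show inductively that $\FF_i\otimes N\otimes H^j$ has no higher cohomology for $j\ge i$. Therefore
$$0\le\chi(\FF_k\otimes N\otimes H^k)=n^{2g}\sum_{j=0}^k(-1)^{k-j}\binom kj q(t+j\epsilon).$$
Divide by $n^{2g}\epsilon^k$, and let $\epsilon\to0$ and $t\to s$. This gives $q^{(k)}(s)\ge0$.
\end{proof}

The second assertion below also follows from \cite{P}.

\begin{proposition}\label{seed}
Let $(A,L)$ be Hodge general of type $(1,\dots,1,d)$, and let $D\equiv L$ be an effective $\QQ$-divisor. Then $(A,D)$ is lc outside a finite set. If $d\le g$, it is lc everywhere.
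\end{proposition}

\begin{proof}
For a rational $s<1$ close to $1$, the ideal $\II_Z=\JJ(sD)$ defines the non-lc locus. By Lemma \ref{deg} and \eqref{min}, $Z$ is finite. Since $L\otimes\II_Z$ is $IT_0$, the map $H^0(L\otimes P)\to H^0(L\otimes P|_Z)$ is onto for all $P\in\Pic^0(A)$. The bundles $L\otimes P$ are the translates of $L$. So if $Z\neq\emptyset$, then $|L|$ has no base points, which forces $d\ge g+1$.
\end{proof}

\begin{proposition}\label{piece}
Let $(B,\theta)$ be Hodge general of type $(e_1,\dots,e_h)$. Suppose that for some $k>1$
$$k^ce_1\cdots e_c\le1\quad(1\le c<h),\qquad e_1\cdots e_h<\Bigl(1-\frac1k\Bigr)^h\frac{h^h}{h!}.$$
Then $\alpha(B,\theta)>1$.
\end{proposition}

\begin{proof}
Choose rational numbers $1<\gamma<s<k$ with
$$\chi(\theta)<(1/\gamma-1/s)^hh^h/h!.$$
We show that $\alpha\ge\gamma$. Otherwise there are $D\equiv\theta$ and $v$ with $\gamma v(D)>\ld(v)$. Put $\II_Z=\JJ(sD)$. By \eqref{val},
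$$v(\II_Z)>(s/\gamma-1)\ld(v)>0 .$$
If $Z$ had codimension $c<h$, Lemma \ref{deg} and \eqref{min} would give $s^ce_1\cdots e_c\ge1$, which is false. So $Z$ is finite. Theorem \ref{dfem} at the centre of $v$, and Lemma \ref{deg} with $c=h$, now give
$$(s/\gamma-1)^hh^h/h!\le\operatorname{length}Z\le s^h\chi(\theta).$$
This contradicts the choice of $\gamma$ and $s$.
\end{proof}

For a fixed multiple of the polarization we will also need the Fourier transform $\Phi$ of \cite{M}.

\begin{lemma}\label{fourier}
Let $X$ be an abelian variety of Picard number one, and $M$ an ample line bundle of type $(1,\dots,1,b)$. If $H^0(M\otimes\II_Z\otimes P)\ne0$ for all $P\in\Pic^0(X)$, then $Z$ is finite of length less than $b$.
\end{lemma}

\begin{proof}
A scheme of positive dimension contains arbitrarily long finite subschemes, so we may assume that $Z$ is finite. Consider the map of vector bundles $u:\Phi(M)\to\Phi(M|_Z)$ on $\hat X$. The ranks are $b$ and $\operatorname{length}Z$, and $\ker u\ne0$ by hypothesis. It suffices to show that $u$ is generically onto.

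Measure first Chern classes as integer multiples of the ample generator of $NS(\hat X)$. By \cite[3.11]{M}, $\phi_M^*\Phi(M)\cong(M^{-1})^{\oplus b}$. Hence $-c_1(\Phi(M))$ has type $b\cdot(1,\dots,1,1/b)$ and is primitive, so $c_1(\Phi(M))=-1$. The same isomorphism shows that every nonzero subsheaf of $\Phi(M)$ has $c_1<0$. So $c_1(\ker u)\le-1$ and $c_1(\operatorname{im}u)\ge0$.

The bundle $\Phi(M|_Z)$ has a filtration with quotients in $\Pic^0(\hat X)$. Thus $T=\operatorname{coker}(u)/\text{torsion}$ has $c_1(T)\le0$. Suppose $T\neq0$, and saturate the induced filtration of $T$. Each nonzero graded piece is torsion free of rank one and receives a nonzero map from an element of $\Pic^0(\hat X)$. So each has $c_1\ge0$, and then each has $c_1=0$. The double dual of the last one is therefore $\Phi(\mathbb C(x))$ for some $x\in X$.

We obtain a nonzero map $\Phi(M|_Z)\to\Phi(\mathbb C(x))$ whose composite with $u$ vanishes. As $\Phi$ is an equivalence, this contradicts the surjectivity of $M\to M|_Z$.
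\end{proof}

\section{Flags of abelian subvarieties}

Let $K$ be an abelian subvariety of $(A,\theta)$, with quotient $\pi:A\to B$ and complementary subvariety $K^\perp$. Let $q:K^\perp\to B$ be the induced isogeny. We give $B$ the $\QQ$-polarization $\theta_B$ defined by $q^*\theta_B=\theta|_{K^\perp}$.

Let $G\equiv m\theta$ be an effective divisor, $m>0$. The vector bundle $E=\pi_*\OO(G)$ commutes with base change, and $G$ defines a section $\sigma$ of it. Let $\fa_G\subset\OO_B$ be the image of $\sigma^\vee:E^\vee\to\OO_B$. On $A\times_BK^\perp\cong K\times K^\perp$ the bundle $\OO(G)$ becomes an exterior tensor product. Hence
\begin{equation}\label{split}
q^*E\cong N^{\oplus r}\quad\text{for a line bundle }N\equiv mq^*\theta_B .
\end{equation}

\begin{lemma}\label{ext}
Let $c>0$ be rational and $\Delta$ an effective $\QQ$-divisor on $B$. Assume that $(B,\Delta+c\cdot\fa_G)$ is lc, and that $(K,cH)$ is lc for every effective divisor $H\equiv m\theta|_K$. Then $(A,cG+\pi^*\Delta)$ is lc.
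\end{lemma}

\begin{proof}
Let $\mu:B'\to B$ be a log resolution of $\fa_G$ and $\Delta$, with $\fa_G\OO_{B'}=\OO(-F)$. Let $\pi':A'\to B'$ be the base change of $\pi$. Locally $\mu^*\sigma$ is an equation of $F$ times a nowhere vanishing section. So $G$ pulls back to $\pi'^*F+G'$, where $G'$ is effective and contains no fibre of $\pi'$.

The crepant pull-back of $cG+\pi^*\Delta$ is $cG'+\pi'^*\Gamma$, where
$$\Gamma=cF+\mu^*\Delta-K_{B'/B}.$$
This has normal crossing support and coefficients at most $1$. Thus near any $b\in B'$ we have $\Gamma\le\sum T_i$, where the $T_i$ are the coordinate hyperplanes of local coordinates at $b$. The restriction of $cG'$ to the fibre $\bigcap\pi'^*T_i$ is lc by assumption. By repeated inversion of adjunction, $(A',cG'+\sum\pi'^*T_i)$ is lc near that fibre.
\end{proof}

\begin{corollary}\label{minalpha}
We have $\lct(\fa_G)\ge\alpha(B,\theta_B)/m$, and
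$$\alpha(A,\theta)\ge\min\{\alpha(K,\theta|_K),\ \alpha(B,\theta_B)\}.$$
\end{corollary}

\begin{proof}
By \eqref{split}, a nonzero component of $q^*\sigma$ defines a divisor $G_1\equiv mq^*\theta_B$ whose equations lie in $q^*\fa_G$. Taking norms, the equations of $q_*G_1\equiv m(\deg q)\theta_B$ lie in $\fa_G^{\deg q}$. This proves the first inequality. The second follows from Lemma \ref{ext} with $\Delta=0$.
\end{proof}

Let $m$ be a positive integer. We call $(B,\theta_B)$ \emph{$m$-good} in either of two cases:

(i) $\alpha(B,\theta_B)>1$;

(ii) $B$ has dimension $h\ge2$ and Picard number one, and for some rational $\lambda>m$ the class $\lambda\theta_B$ has type $(1/a,1,\dots,1,b)$, with positive integers $a,b$ such that $b\le a\,\ell(m,h)$.

\begin{lemma}\label{good}
If $(B,\theta_B)$ is $m$-good, then $\lct(\fa_G)>1/m$.
\end{lemma}

\begin{proof}
Case (i) is Corollary \ref{minalpha}. In case (ii) there is an isogeny $p:X\to B$ of degree $a$ such that $\lambda p^*\theta_B$ is the class of a line bundle $M$ of type $(1,\dots,1,b)$. Put $V=M\otimes p^*E^\vee$. By \eqref{split} and $\lambda>m$, a further isogeny turns $V$ into a sum of ample line bundles. So $V$ is $IT_0$.

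By \cite[Proposition 2.13]{PP1}, the map
$$\bigoplus_{P\in U}H^0(V\otimes P)\otimes P^{-1}\to V$$
is then onto for every nonempty open $U\subset\Pic^0(X)$. Since $M\otimes p^*\fa_G$ is a nonzero quotient of $V$, we get $H^0(M\otimes p^*\fa_G\otimes P)\ne0$ for a dense set of $P$, hence for all $P$. By Lemma \ref{fourier}, $\fa_G$ has colength less than $b/a\le\ell(m,h)$. Lemma \ref{count} concludes the proof.
\end{proof}

The \emph{pieces} of a flag $K_0\subset\dots\subset K_n=A$ are $K_0$ and the quotients $K_j/K_{j-1}$, with the induced $\QQ$-polarizations.

To construct flags, cut a sequence $(e_1,\dots,e_g)$ into consecutive blocks. A \emph{transfer} of a positive integer $a$ multiplies an entry of one block by $a$ and divides an entry of the next block by $a$. We allow several transfers between two adjacent blocks, provided that they involve disjoint pairs of entries.

\begin{lemma}\label{flag}
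Given blocks and transfers, there is an $(A,\theta)$ of type $(e_1,\dots,e_g)$ with a flag whose pieces are Hodge general and have as types the blocks of the modified sequence.
\end{lemma}

\begin{proof}
Take orthogonal planes with bases $x,y$ and $x',y'$, on which the form has values $u$ and $u'$. The sublattice spanned by $x$ and $ay+y'$ is primitive of type $(au)$. The quotient has basis $x',y$. These vectors project orthogonally to $x'-\frac{u'}{au}x$ and $-y'/a$, so the quotient has type $(u'/a)$.

Apply this to all transfers leaving the first block, and add the untouched planes of that block. We get a primitive sublattice of the required type. Its quotient is again a sum of planes, so we can repeat.

The resulting filtration of the lattice splits orthogonally over $\mathbb R$. Choose on each summand a very general complex structure compatible with the form. Their direct sum defines $A$, and Theorem \ref{hodge}(i) applies to the pieces.
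\end{proof}

\section{Two constructions}

\begin{proposition}\label{special}
There are absolute constants $C,g_0$ with the following property. Let $g\ge g_0$, let $\tau\ge1$ be rational, and let $(d_1,\dots,d_g)$ be a type with
$$d_1\cdots d_g\le\tau^g\exp(g-C\log^3g).$$
Assume either that $\tau=1$ and $d_{100}=1$, or that $d_{g-1}=1$. Then some $(A,L)$ of this type contains an abelian fivefold $K$ such that, for $\theta=L/\tau$,
$$\alpha(K,\theta|_K)\ge1,\qquad\alpha(A/K,\theta_{A/K})>1 .$$
\end{proposition}

\begin{proof}
Put $e_i=d_i/\tau$ and $U(x)=\sum_{i\le x}(1-\log e_i)$, so that $U(g)\ge C\log^3g$. We apply Lemma \ref{flag} with one transfer at each cut, from the entry just before it to the entry just after it. The \emph{state} $(x,a)$ records a cut after the $x$-th entry with transfer $a$. Its \emph{loss} is $U(x)-\log a$.

The first state is $(5,a_0)$, where $a_0=\max\{5,n^5\}$ and $n=\lfloor\tau\rfloor$. Its loss is at most $5+5\log2$. The first block gives $K$, and $L|_K$ has type $(1,1,1,1,a_0)$. If $a_0=5$, then $\alpha(K,\theta|_K)\ge1$ by Proposition \ref{seed}. Otherwise we subdivide this block with transfers $n,n^2,n^3,n^4$. Its pieces are then elliptic curves of degree $n/\tau\le1$, and Corollary \ref{minalpha} gives the same bound.

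A \emph{step} from $(x,a)$ has a length $h$ and a parameter $k\ge h+1$. Put
$$R=\frac{a}{e_{x+1}\cdots e_{x+h}}\Bigl(1-\frac1k\Bigr)^h\frac{h^h}{h!}.$$
The step is allowed if
\begin{equation}\label{allowed}
R>1\quad\text{and}\quad k^ce_{x+1}\cdots e_{x+c}\le a\quad(1\le c<h).
\end{equation}
It leads to $(x+h,a')$ with $a'=\lceil R\rceil-1\ge R/2$. By Proposition \ref{piece}, the corresponding piece has $\alpha>1$. This remains true if $a'$ is replaced by $1$, as we do when $x+h=g$. By Corollary \ref{minalpha}, it therefore suffices to reach $x=g$ by allowed steps.

We have $(1-1/k)^h\ge1/e$ and $h^h/h!\ge e^{h-1}/\sqrt h$. Hence
\begin{equation}\label{R}
\log R\ge\log a+U(x+h)-U(x)-\log(e^2\sqrt h),
\end{equation}
and a step increases the loss by at most $\log(15\sqrt h)$. Put $\Lambda=C_0\log^3g$, where the absolute constant $C_0$ is fixed in the third stage.

\emph{First stage.} Take $47$ steps with $h=2$ and $k=a$. The entries involved have index at most $99$, so they are at most $1$. Thus \eqref{allowed} holds and $R\ge2(a-1)^2/a>2a-4$. So $a-4$ at least doubles at each step, and we arrive at $a>2^{47}>10^{14}$.

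\emph{Second stage.} We have $e_i\le2$ for $i\le g/20$. This is clear if $d_{g-1}=1$. If $\tau=1$, it holds because $3^{19g/20}>e^g$. Take steps with $h=8$ and $k=50$. They are allowed in this range, since $100^7\le a$ and
$$R\ge a\,(0.98)^8\,\frac{8^8}{8!\,2^8}>1.38\,a .$$
So $a'\ge1.3\,a$. Stop as soon as $\log a\ge\Lambda$. The position $x_1$ and the loss $\delta_1$ are then $O(\log^3g)$. In particular $x_1\le g/20$ if $g_0$ is large.

\emph{Third stage.} Put $\rho(x)=\min\{x-x_1,g-x\}$, and take steps with
$$h=\max\{1,\lfloor\rho(x)/(100\log g)\rfloor\},\qquad k=h+1 .$$
There are $O(\log g)$ steps with $\rho<100\log g$. The others have $h\ge\rho/(200\log g)$, so $O(\log g)$ of them start in each dyadic range of $\rho$. Thus $g$ is reached in $O(\log^2g)$ steps, uniformly in $x_1$. Fix $C_0$ so that this number of steps, multiplied by $\log(15\sqrt g)$, is at most $\Lambda$.

It remains to check \eqref{allowed}. Put $V=U-\delta_1-\Lambda$. Then $V(x_1)\ge0$, and $V(g)\ge0$ if $C$ is large. The increments $1-\log e_i$ of $V$ are nonincreasing. For $i<g$, each is either at least $1-\log2>0.09$ or at most $1-\log3<-0.09$. Summing from $x_1$ in the first case and from $g$ in the second, we get
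$$V(y)\ge0.09\,\rho(y)\qquad(x_1\le y\le g).$$

By induction and the choice of $C_0$, each step starts from a state with
$$\log a\ge V(x)+\log(15\sqrt g).$$
So \eqref{R} gives $\log R>V(x+h)\ge0$. If $1\le c<h$, then $\rho(x+c)\ge\rho(x)/2\ge50h\log g$. Hence
$$\log\frac a{e_{x+1}\cdots e_{x+c}}\ge V(x+c)-c\ge4h\log g-c\ge c\log k .$$
Thus every step is allowed.
\end{proof}

Put $c_m=(1+1/m)^{m+1}$.

\begin{proposition}\label{specialm}
Fix $m\ge1$ and $0<\epsilon<1$. If $g$ is large and $d\le(c_m-\epsilon)^g$, then some $(A,L)$ of type $(1,\dots,1,d)$ has the following property. For every effective divisor $G\equiv mL$, the pair $(A,\frac1mG)$ is lc and all its lc centres have codimension at most $5$.
\end{proposition}

\begin{proof}
It suffices to find a flag whose first piece is Hodge general of type $(1,1,1,1,5)$ and whose other pieces are $m$-good. Indeed, $K_0$ then has the property by Proposition \ref{seed}. Suppose that $K_{j-1}$ has it, and let $G\equiv mL|_{K_j}$ be effective. By Lemmas \ref{ext} and \ref{good}, $(K_j,\frac1mG+t\pi^*\Delta)$ is lc for every effective $\Delta$ on $K_j/K_{j-1}$ and all small $t\ge0$. So every lc centre of $(K_j,\frac1mG)$ dominates $K_j/K_{j-1}$. Restricting a log resolution to a general fibre, it cuts out an lc centre of the same codimension there. Hence $K_j$ has the property.

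Fix $h\ge2$. Put $\ell=\ell(m,h)$ and $n_j=1+m+\dots+m^{h-j}$ for $0\le j\le h$. Then $n_{j-1}/n_j>m$ and $n_h=1$. Consider a state $(x,a)$, in the sense of the previous proof, with $a\ge(2n_0)^h$. Set
$$b_0=\lfloor a/(2n_0)^h\rfloor,\qquad b_j=\ell^jb_0 .$$

A \emph{round} consists of $h+1$ blocks of length $h$, numbered $0,\dots,h$. For $j<h$, pair the entries of block $j$ with those of block $j+1$ in reverse order. Transfer $n_jb_j$ from the last entry of block $j$, and $n_j$ from each of its other entries. The round ends in the state $(x+h(h+1),b_h)$. Its pieces have types
$$n_0\cdot\Bigl(\frac1a,1,\dots,1,b_0\Bigr),\qquad \frac{n_j}{n_{j-1}}\cdot\Bigl(\frac1{b_{j-1}},1,\dots,1,b_j\Bigr)\quad(1\le j\le h).$$
The first has $\alpha>1$, by Proposition \ref{piece} with $k=2$. The others are $m$-good by case (ii) of the definition.

Since $n_0\le(h+1)m^h$, a round multiplies $a$ by at least
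$$\frac12\Bigl(\frac{\ell}{2(h+1)m^h}\Bigr)^h .$$
As $h\to\infty$ we have $\ell^{1/h}\to(m+1)^{m+1}/m^m$, so the $h(h+1)$-th root of this factor tends to $c_m$. Fix $h$ for which that root exceeds $c_m-\epsilon/2$.

Start from the state $(5,5)$. Take steps of length $2$, as in the first stage above, until $a\ge(2n_0)^h$. Their number depends only on $m$ and $h$. Then perform rounds until between $1$ and $h(h+1)$ entries remain. For large $g$ we now have
$$a\ge(c_m-\epsilon/2)^{g-O(1)}>d+h(h+1).$$
Finish with blocks of length one and transfers $a-1,a-2,\dots$. These last pieces are elliptic curves of degree less than $1$, so they have $\alpha>1$.
\end{proof}

\section{General polarizations}

Fix a type with $d_6=1$, and put $d=d_1\cdots d_g$. Using level structures, choose an irreducible variety $S$ carrying a family of pairs $(A,L)$ in which every polarized abelian variety of this type occurs.

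\begin{lemma}\label{low}
For $(A,L)$ in a dense open subset of $S$:

{\rm (a)} every nonzero effective divisor of degree less than $2L^g$ is numerically equivalent to $L$;

{\rm (b)} for $2\le c\le5$, every subvariety of codimension $c$ has degree at least $2L^g/c!$.
\end{lemma}

\begin{proof}
Effective cycles of bounded degree form a proper family over $S$, so both conditions are open. Likewise, the locus where $L^c/c!$ is effective for some $2\le c\le5$ is closed.

This locus does not contain a product $X\times Y$ with $X$ a general principally polarized sixfold. Indeed, restriction to a general $X\times\{y\}$ would contradict Theorem \ref{hodge}(ii). A Hodge general member outside this locus satisfies (a) and (b) by \eqref{min}.
\end{proof}

Let $\HH$ be the family of subschemes $Z$ of the fibres which are empty or of codimension at least $6$, and which satisfy
$$0\le\chi(\II_Z\otimes L^j)\le j^gd\qquad(2\le j\le g+2).$$
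Only finitely many Hilbert polynomials occur, so $\HH$ is proper over $S$. For a positive integer $n$ and a rational $t>0$, consider the condition

\medskip
\noindent$(*_{n,t})$\quad $(A,\frac1nG+t\cdot\II_Z)$ is lc for all effective divisors $G\equiv nL$ and all $Z\subset A$ in $\HH$.
\medskip

\noindent The pairs $(G,Z)$ form a proper family over $S$, so $(*_{n,t})$ is an open condition.

\begin{lemma}\label{plt}
Suppose that $(A,L)$ satisfies {\rm (a)}, {\rm (b)} and $(*_{n,t})$.

{\rm (i)} The pair $(A,\frac1nG)$ is plt for every effective divisor $G\equiv nL$.

{\rm (ii)} If $nt\ge20$, then $(A,D)$ is plt for every effective $\QQ$-divisor $D\equiv L$.
\end{lemma}

\begin{proof}
First observe that an $\frac{11}{10}$-positive ideal cosupported in codimension at least $2$ defines a member of $\HH$. The bounds on $\chi$ follow from vanishing. The bound on the codimension follows from Lemma \ref{deg} and (b), because $(11/10)^5<2$.

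(i) Put $D=\frac1nG$. Taking $Z=\emptyset$ shows that $(A,D)$ is lc. By (a), either $\lfloor D\rfloor=0$ or $D$ is a prime divisor. Let $\II_Z$ be $\JJ(D)$ in the first case and $\adj(D)$ in the second. Then $Z\in\HH$. An exceptional $v$ with $v(D)=\ld(v)$ would have $v(\II_Z)>0$ by \eqref{val}, contradicting $(*_{n,t})$.

(ii) Every $D$ is a convex combination of prime divisors $F\equiv L$ and of at most one $\QQ$-divisor in the class of $L$ with no such component. The pairs $(A,F)$ are plt by (i), and convex combinations preserve this property. So assume that $D$ has no such component. By (a), its coefficients are at most $1/2$. Hence $\II_Z=\JJ(\frac{11}{10}D)$ defines a member of $\HH$.

The nonzero sheaf $L^n\otimes\JJ((n-1)D)$ is $IT_0$. Its Fourier transform is thus a nonzero vector bundle, so the sheaf has a nonzero section. Let $G\in|nL|$ be its divisor. If $v(D)\ge\ld(v)$ for some $v$, then \eqref{val} gives
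$$\frac1nv(G)+t\,v(\II_Z)>\Bigl(\frac{n-2}n+\frac t{10}\Bigr)\ld(v)\ge\ld(v).$$
This contradicts $(*_{n,t})$.
\end{proof}

\begin{theorem}\label{main}
There is an absolute constant $C$ with the following property. Let $(A,L)$ be a general polarized abelian variety of type $(d_1,\dots,d_g)$, where $g\ge100$, $d_{100}=1$ and
$$d_1\cdots d_g\le\exp(g-C\log^3g).$$
Then $(A,D)$ is plt for every effective $\QQ$-divisor $D\equiv L$. More precisely, either $(A,D)$ is Kawamata log terminal, or $D$ is a prime divisor which is normal with rational singularities.
\end{theorem}

Here ``general'' refers to a single Zariski open set, independent of the denominators of $D$.

\begin{proof}
Enlarging $C$ makes the hypothesis empty for $100\le g<g_0$. So take $(A_0,L_0)$ and $K$ from Proposition \ref{special} with $\tau=1$, and let $\pi:A_0\to B$ be the quotient, with induced $\QQ$-polarization $L_B$. Choose a rational $\eta>0$ with $\alpha(B,L_B)\ge1+\eta$. The class $L_0+\eta\pi^*L_B$ restricts to $L_0|_K$ and induces $(1+\eta)L_B$ on $B$. By Corollary \ref{minalpha},
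\begin{equation}\label{slack}
\alpha(A_0,L_0+\eta\pi^*L_B)\ge1 .
\end{equation}

Let $M$ be an ample line bundle on $B$ proportional to $L_B$, and choose $r$ with $L_0^r\otimes\pi^*M^{-1}$ very ample. The subschemes $Z\subset A_0$ in $\HH$ form a bounded family. So, uniformly in $Z$,
$$h^0(Z,\pi^*M^j)\le h^0(Z,L_0^{rj})=O(j^{g-6}).$$
Since $\dim B=g-5$, for one large $j$ every such $Z$ is a subscheme of $\pi^*\Delta$ for some $\Delta\in|jM|$. Define $t$ by $tjM\equiv\eta L_B$. By \eqref{slack}, $(A_0,L_0)$ satisfies $(*_{n,t})$ for every $n$.

Fix $n\ge20/t$. Then $(*_{n,t})$, (a) and (b) all hold on a dense open subset of $S$, and Lemma \ref{plt}(ii) applies. By (a), either $\lfloor D\rfloor=0$ or $D$ is prime.
\end{proof}

\begin{theorem}\label{fixed}
Fix $m\ge1$ and $0<\epsilon<1$, and let $g$ be sufficiently large. Let $(A,L)$ be a general polarized abelian variety of dimension $g$ and type $(1,\dots,1,d)$, with
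$$d\le\bigl((1+1/m)^{m+1}-\epsilon\bigr)^g .$$
Then $(A,\frac1mG)$ is plt for every effective divisor $G\equiv mL$. In particular, for $d\le(4-\epsilon)^g$ every member of $|L|$ is normal with rational singularities.
\end{theorem}

\begin{proof}
Let $(A_0,L_0)$ be given by Proposition \ref{specialm}. No $Z\subset A_0$ in $\HH$ contains an lc centre of $(A_0,\frac1mG)$. Hence $(A_0,\frac1mG+t\cdot\II_Z)$ is lc for some $t>0$ depending on $(G,Z)$. Log canonicity is open and the space of pairs $(G,Z)$ is noetherian, so one $t$ works for all of them. Thus $(*_{m,t})$ holds on a dense open subset of $S$. Lemmas \ref{low} and \ref{plt}(i) conclude the proof.
\end{proof}

\begin{remark}\label{sharp}
Both exponential rates are optimal. On any $(A,L)$, if $m^gd>\binom{(m+1)g}{g}$, then some $G\in|mL|$ has multiplicity greater than $mg$ at the origin, and $(A,\frac1mG)$ is not lc. Since
$$\binom{(m+1)g}{g}<\Bigl(\frac{(m+1)^{m+1}}{m^m}\Bigr)^g,$$
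this happens whenever $d\ge c_m^g$. If $d>g^g/g!$, it happens for all large $m$. The same count gives $\alpha(A,L)\le g/(L^g)^{1/g}$.
\end{remark}

\begin{corollary}\label{alpha}
Let $g\ge g_0$, let $d\ge1$ be arbitrary, and let $(A,L)$ be very general of type $(1,\dots,1,d)$. Then
$$\min\Bigl\{1,\ e^{-C\log^3g/g}\,\frac g{(L^g)^{1/g}}\Bigr\}\le\alpha(A,L)\le\min\Bigl\{1,\ \frac g{(L^g)^{1/g}}\Bigr\}.$$
\end{corollary}

\begin{proof}
The upper bound follows from $|L|\ne\emptyset$ and Remark \ref{sharp}. Let $\tau\ge1$ be rational with $d\le\tau^g\exp(g-C\log^3g)$. By Proposition \ref{special} and Corollary \ref{minalpha}, some member of $S$ has $\alpha\ge1/\tau$. This condition is a countable intersection of open conditions, one for each denominator. So a very general member satisfies it for all such $\tau$. Finally $e\,d^{-1/g}\ge g/(L^g)^{1/g}$, because $g!\ge(g/e)^g$.
\end{proof}

\begin{remark}
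We have not optimized the number $100$ in Theorem \ref{main}, but some condition on the type is needed, even when $d_1=1$. If $L$ has type $(1,2,\dots,2)$, there is an isogeny $p:X\to A$ of degree $2$ with $p^*L\equiv2\Theta$ for a principal polarization $\Theta$. The divisor $p_*\Theta\equiv L$ pulls back to a sum of two translates of $\Theta$, so it is not normal. This example does not rule out log canonicity.
\end{remark}

\begin{question}
Let $(A,L)$ be a very general polarized abelian variety with $d_1=1$ and $L^g\le g^g$. Is $(A,D)$ log canonical for every effective $\QQ$-divisor $D\equiv L$? For $d_{100}=1$, Theorem \ref{main} gives a positive answer when $(L^g)^{1/g}\le g-C\log^3g$.
\end{question}

\end{document}
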